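# Packing unit squares into a large square: Scaling regimes and the optimal exponent in the Erdős–Graham problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, the least area left uncovered when unit squares of arbitrary orientation are packed into a square of large side length $L$. There are four regimes, depending on the fractional part of $L$. If it stays away from $0$ and $1$, the uncovered area is of order $L^{3/5}$. This answers a question of Erdős and Graham and improves the lower bound $L^{1/2}$ of Roth and Vaughan. Just below an integer the order is $L^{3/8}$. The proofs treat the walls of the container as incompatible boundary conditions, which force either tilted regions or arrays of defects.

## 1 Introduction

We consider packings of $\Omega=[0,L]^2$ by unit squares that may be translated and rotated freely. Let $W(L)$ be the least possible uncovered area, and set
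$$\delta:=\lfloor L\rfloor+1-L\in(0,1].$$
Axis-parallel squares leave an area of order $(1-\delta)L$. In 1975, Erdős and Graham [6] discovered that slightly tilted squares do much better. They asked for the true order of $W(L)$ and suggested that it might be $L^{1/2}$. Our main result (Theorem 2.2) is that, for all large $L$,
$$W(L)\asymp\min\Big\{(1-\delta)L,\ \ \delta^{2/5}L^{3/5}+\delta^{3/11}L^{6/11}+L^{3/8}\Big\}.\tag{1.1}$$
We now compare this with earlier work and describe where the method comes from.

**Scaling laws.** The upper bound $O(L^{7/11})$ of [6] was lowered by Montgomery (unpublished), by Chung and Graham [4], and by Wang, Dong and Li [13]. The bound $O(L^{3/5})$ was announced in [5]. That paper contains an error [1], and proofs were given by Bui [3] and McClenagan [10]. The best lower bound known to us is due to Roth and Vaughan [12]: if $(1-\delta)L>1/6$, then $W(L)\ge c\,(L\operatorname{dist}(L,\mathbb Z))^{1/2}$. By (1.1), the correct exponent is $3/5$.

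**Almost integer side lengths.** The bound of [12] degenerates as $\delta\to0$. Let $s(N)$ be the side length of the smallest square that holds $N$ unit squares. A much studied question is for which $k$ one has $s(n^2-k)=n$, see the survey [7]. Nagamochi [11] treated $k\le2$, and $k=3$ was verified for several small $n$, see e.g. [2]. We show that the largest such $k$ is of order $n^{3/8}$ (Corollary 2.4).

**Method.** We transfer an idea that Ginster, Koser and Zwicknagl [8] used for a frustrated spin system with incompatible boundary data. In their lower bound, each vortex costs a fixed amount of energy. A configuration of low energy therefore has a potential. This potential is pinned at the boundary, and it is compared on slices with the slope preferred in the bulk. In their upper bound, a periodic array of vortices along the boundary removes the incompatibility.

Here the potential is the position of a square modulo $1$. In a band whose uncovered area is below a fixed threshold no row of squares can end, so the wall pins this potential. Where two such bands cross, the centers lie close to a translate of $\mathbb Z^2$. Tilted squares can have such centers only if both rows and columns slip, and this opens holes. The last step is a quantitative form of the planar case of Keller's problem [9]: a tiling by parallel unit squares consists of rows or of columns. For the upper bound we use a periodic array of defects along a slanted wall.

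**Outline.** Section 2 contains the definitions and the statements. Section 3 collects properties of slices that follow the squares. In Section 4 we prove a rigidity estimate for these slices, and in Section 5 we prove (1.1).

## 2 The mathematical model and main results

### 2.1 Notation

We write $\|x\|:=\operatorname{dist}(x,\mathbb Z)$, $B_r(p)$ for open discs, and $|\cdot|$ for Lebesgue measure. The constants $c,C>0$ and those implicit in $O(\cdot)$ and $\asymp$ are absolute. A *packing* is a family of closed unit squares with disjoint interiors. For a polygon $T$, let $W(T)$ be the least area left uncovered by a packing contained in $T$.

### 2.2 Packings and their tilt field

Fix an optimal packing of $\Omega$, and write $W:=W(L)$ and $E:=W+1$. We extend the packing to the plane by tiling each of the quadrants
$$(-\infty,0]\times(-\infty,L],\quad(-\infty,L]\times[L,\infty),\quad[L,\infty)\times[0,\infty),\quad[0,\infty)\times(-\infty,0]$$
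with axis-parallel unit squares. The uncovered set $G\subset\Omega$ has area $W$.

A square $S$ has center $z_S=(x_S,y_S)$, tilt $\theta_S\in(-\pi/4,\pi/4]$, and axes $\xi_S=(\cos\theta_S,\sin\theta_S)$ and $\xi_S^\perp=(-\sin\theta_S,\cos\theta_S)$. Its *top* and *bottom* sides are those parallel to $\xi_S$. We set $\theta:=\theta_S$ in the interior of each $S$ and $\theta:=0$ elsewhere. For $p=(x,y)\in S$ let
$$u_S(p):=\xi_S\cdot(p-z_S)+\tfrac12=x-x_S+\tfrac12+O(|\theta_S|).\tag{2.1}$$
Thus $u_S=0$ on the left side of $S$ and $u_S=1$ on its right side. The local waste is measured by $g(p):=|G\cap B_6(p)|$ and $g_S:=\sup_Sg$. Clearly
$$\int_{\mathbb R^2}g+\sum_Sg_S\le CW.\tag{2.2}$$

Fix a mollifier $\rho$ supported in $B_1(0)$. Fix also $F\in C_c^\infty(\mathbb C;[-\frac12,\frac12])$ with $F(e^{4\mathrm it})=\tan t$ for $|t|\le\pi/8$. We define
$$\zeta_S:=e^{4\mathrm i\theta_S},\qquad Z:=\rho*\sum_S\zeta_S1_S,\qquad b:=F(Z).$$
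The *tilt field* $b$ is smooth, with $|b|\le\frac12$ and $|\nabla b|\le C$. Outside $(-1,L+1)^2$ we have $Z=1$ and $b=0$.

### 2.3 Slices

The *horizontal slice* with label $y\in\mathbb R$ is the curve $\gamma_y(x)=(x,h(x,y))$, where
$$\partial_xh=b(x,h),\qquad h(0,y)=y.$$
These curves foliate the plane. Let $Y(p)$ be the label of the slice through $p$. We define the excess length and the accumulated waste by
$$\phi(x,y):=\int_0^x\big(\sqrt{1+b^2}-1\big)\circ\gamma_y,\qquad v(y):=\int_{-2}^L(g+1_G)\circ\gamma_y .$$

A label $y\in(0,L)$ is *regular* if $v(y)\le c_0$ and $\gamma_y([0,L])$ meets no top or bottom side of any square. The small constant $c_0$ is fixed in Lemma 3.2. Set $w(y):=v(y)$ for regular $y$, and $w(y):=1$ for all other $y\in\mathbb R$.

*Vertical slices* $\tilde\gamma_x(y)=(\tilde h(y,x),y)$ are defined by $\partial_y\tilde h=-b(\tilde h,y)$ and $\tilde h(0,x)=x$. We write $X,\tilde\phi,\tilde w$ for the corresponding objects, with left and right sides in place of top and bottom sides. Every statement about horizontal slices has a vertical counterpart with the same proof.

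### 2.4 Main results

The first result bounds the length that a typical slice can gain by tilting.

**Theorem 2.1 (Rigidity along slices).** *There is $\tau_0>0$ such that the following holds for $0<\tau\le\tau_0$. All $y\in(0,L)$ outside a set of measure at most $CE/\tau$ are regular and satisfy*
$$w(y)\le\tau,\qquad\phi(L,y)\le C\big(\tau+L\tau^4+E\tau^{3/2}\big).$$

The proof is given in Section 4. The second result is the scaling law.

**Theorem 2.2 (Scaling law).** *Let $\sigma:=\delta^{2/5}L^{3/5}+\delta^{3/11}L^{6/11}+L^{3/8}$. There are $c,C,L_0>0$ such that for all real $L\ge L_0$*
$$c\min\{(1-\delta)L,\sigma\}\le W(L)\le C\min\{(1-\delta)L,\sigma\}.$$

*Proof.* The upper bound is Proposition 5.1, and the lower bound is Proposition 5.3. ∎

**Remark 2.3.** The four regimes are
$$W(L)\asymp\begin{cases}(1-\delta)L&\text{if }1-L^{-2/5}\le\delta\le1,\\ \delta^{2/5}L^{3/5}&\text{if }L^{-3/7}\le\delta\le1-L^{-2/5},\\ \delta^{3/11}L^{6/11}&\text{if }L^{-5/8}\le\delta\le L^{-3/7},\\ L^{3/8}&\text{if }0<\delta\le L^{-5/8}.\end{cases}$$

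**Corollary 2.4.** *For large $n$, the largest $k$ with $s(n^2-k)=n$ satisfies $k\asymp n^{3/8}$.*

*Proof.* For $L<n$ close enough to $n$, an optimal packing has $n^2-k-1$ squares. Hence $k+1=\lim_{L\uparrow n}W(L)$. ∎

## 3 Preliminaries

We first show that a change of tilt wastes a proportional area. This fact is due to Roth and Vaughan [12]. We include a proof of the version we need.

**Lemma 3.1.** *If the squares $S$ and $T$ meet $B_4(p)$, then $|\zeta_S-\zeta_T|\le Cg(p)$.*

*Proof.* Let $S\ne T$ and $t>2g(p)$. Translate the segment $[z_S,z_T]$ orthogonally by $r\in(-\frac12,\frac12)$. The resulting segment $I_r\subset B_6(p)$ joins $S$ to $T$. By Fubini's theorem, $I_r\cap G$ has length at most $t$ for a set of $r$ of measure more than $\frac12$.

Let $U,V$ be squares with $\alpha:=\operatorname{dist}(\theta_U-\theta_V,\frac\pi2\mathbb Z)>0$. They are separated by a line containing a side of one of them, say of $U$. Suppose $I_r$ contains points of $U$ and $V$ at distance at most $t$. Then it contains a point of $\partial V$ within distance $t$ of that line. These points of $\partial V$ form a set of length at most $4t/\sin\alpha$, which bounds the measure of such $r$.

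Only boundedly many squares meet $B_6(p)$. Hence, for some $r$, all pairs of consecutive squares along $I_r$ have $\alpha\le Ct$. Summing along $I_r$ and letting $t\downarrow2g(p)$ proves the claim. ∎

By the lemma, $|\nabla Z|\le Cg(p)$ on $B_3(p)$. Also $|Z-\zeta_S|\le Cg(p)$ on $B_3(p)$ whenever $S$ meets $B_4(p)$. Therefore
$$\sup_{B_3(p)}|\nabla b|\le Cg(p),\qquad|b(p)-\tan\theta_S|\le Cg(p)\quad\text{if }p\in S,\ |\theta_S|\le\tfrac\pi8.\tag{3.1}$$

Let $\gamma$ be a horizontal slice or a horizontal line, parametrized by the abscissa. Let $x\ge0$ and $V:=\int_{-2}^xg\circ\gamma$. Then
$$|b(\gamma(x))|\le CV,\qquad|\theta_S|\le CV\quad\text{if }\gamma(x)\in S.\tag{3.2}$$
Indeed, $Z(\gamma(-2))=1$, so $|Z\circ\gamma-1|\le CV$ on $[-2,x]$. For the second bound, compare $\zeta_S$ with $Z(\gamma(x'))$ at a point $x'\in[x-1,x]$ where $g(\gamma(x'))\le V$.

**Lemma 3.2.** *If $c_0$ is small enough, the following statements hold.*

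(i) $\int_0^Lw\le CW$.

(ii) *Let $y$ be regular and $0\le x\le L$. Then $0<h(x,y)<L$ and $|b(\gamma_y(x))|\le Cw(y)$. For $|y'-y|\le1$,*
$$\int_0^L|\nabla b|\circ\gamma_{y'}\le Cw(y),\qquad0.9\le\partial_yh(x,y')\le1.1.$$

(iii) *Let $y$ be regular. Then $\|L+\phi(L,y)\|\le Cw(y)$. If $0\le x\le L$ and $\gamma_y(x)\in S$, then*
$$|\theta_S|+\|x_S-\tfrac12+\phi(x,y)\|\le Cw(y).$$

(iv) *$X$ and $Y$ map $\Omega$ into $\Lambda:=[-1,L+1]$. For Borel functions $f_1,f_2:\Lambda\to[0,1]$ and regular $y$,*
$$\int_0^Lf_1(X\circ\gamma_y)\le\int_\Lambda f_1+CW,\qquad\int_\Omega f_1(X)f_2(Y)\le\Big(\int_\Lambda f_1+CW\Big)\Big(\int_\Lambda f_2+CW\Big).$$

*Proof.* We use the identities
$$\partial_yh=\exp\int_0^x\partial_2b\circ\gamma_y,\qquad\nabla Y=\frac{(-b,1)}{\partial_yh},\qquad\nabla X=\frac{(1,b)}{\partial_x\tilde h}.\tag{3.3}$$

(i) Follow each slice from $x=-2$ until the integral defining $v$ reaches $c_0$, or until $x=L$. On this part $\partial_yh\ge c$ by (3.1) and (3.3). A change of variables and (2.2) give $\int\min\{v,c_0\}\,dy\le CW$.

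Suppose that $v(y)\le c_0$ and that $\gamma_y([0,L])$ meets a top or bottom side of $S$ at $p$. By (3.2), $|\theta_S|\le\pi/8$. The derivative of $Y$ along that side therefore satisfies
$$|\xi_S\cdot\nabla Y(p)|\le C|\tan\theta_S-b(p)|\le Cg_S.$$
By the area formula, the set of all such labels has measure at most $C\sum_Sg_S\le CW$. This proves (i).

(ii) The top and bottom of $\Omega$ are covered by bottom and top sides of exterior squares. A regular slice cannot meet them. The bound on $b$ is (3.2).

Let $\Delta(x):=h(x,y')-h(x,y)$. As long as $|\Delta|<3$, (3.1) gives $|\Delta'|\le C|\Delta|\,g\circ\gamma_y$. By Gronwall's lemma, $|\Delta|\le2$ on $[0,L]$. Hence $|\nabla b|\circ\gamma_{y'}\le Cg\circ\gamma_y$, and the remaining claims follow from (3.3).

(iii) The bound on $\theta_S$ is (3.2). Along $\gamma_y([0,L])$ define $u:=u_S$ in each square $S$ and $u:=0$ in $G$. The slice meets boundaries of squares only in left and right sides, where $u_S\in\{0,1\}$. So $u$ is well defined and continuous modulo $1$, and it is an integer at $x=0$ and $x=L$.

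In $G$ its derivative vanishes. In $S$, by (3.1),
$$\frac{d}{dx}\,u\circ\gamma_y=\cos\theta_S+b\sin\theta_S=\sqrt{1+b^2}+O(g).$$
Thus $\|u(\gamma_y(x))-x-\phi(x,y)\|\le Cw(y)$. Taking $x=L$ gives the first claim, and (2.1) gives the second.

(iv) The lines at heights $-1$ and $L+1$ are slices, so $Y(\Omega)\subset\Lambda$. The same holds for $X$. For $0\le x\le L$ we have
$$\partial_yh(x,y)\le K(y):=1+\int_0^L|\nabla b(\gamma_y(x'))|\,\partial_yh(x',y)\,dx'.$$
Moreover $\int(K-1)\,dy\le\int|\nabla b|\le CW$. Define $\tilde K$ in the same way for vertical slices.

By (3.3), $X$ increases strictly along horizontal slices, and in $\Omega$ it does so at rate at least $1/\tilde K(X)$. In particular $(X,Y)$ is injective. Its Jacobian in $\Omega$ is at least $1/(\tilde K(X)K(Y))$. Both estimates follow by changing variables. ∎

## 4 Proof of the rigidity result

### 4.1 Pinning by the boundary

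In a band of slices with small total waste, the left wall forces all centers in a disc to have almost the same abscissa modulo $1$.

**Lemma 4.1.** *There is $\eta_0>0$ with the following property. Let $p_0\in\Omega$, $y_0:=Y(p_0)$ and $k\ge1$, and assume*
$$\int_{y_0-10k}^{y_0+10k}w\le\eta\le\eta_0.$$
*Then $B_{4k}(p_0)$ meets neither the top nor the bottom of $\Omega$, and it contains no uncovered disc of radius $\frac14$. Let $\mathcal S$ be the set of squares $S\subset\Omega$ with $z_S\in B_{3k}(p_0)$. There is $\alpha\in\mathbb R$ such that*
$$\max_{S\in\mathcal S}\big(|\theta_S|+\|x_S-\alpha\|\big)\le C\eta,\qquad\sum_{S\in\mathcal S}\|x_S-\alpha\|\le C\eta k.$$

*Proof.* ***Step 1. Geometry of the band.*** Let $I:=[y_0-9k,y_0+9k]$ and $\bar w(y):=\int_{y-1}^{y+1}w$. Within distance $1$ of each $y\in I$ there is a label $y'$ with $w(y')\le\bar w(y)\le\eta$. Such a label is regular. By Lemma 3.2(ii),
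$$\int_0^L|\nabla b|\circ\gamma_y\le C\bar w(y),\qquad0.9\le\partial_yh(x,y)\le1.1\qquad(y\in I,\ 0\le x\le L).\tag{4.1}$$
Thus $|\nabla Y|\le2$ at points of $\Omega$ with label in $I$. Since $\Omega$ is convex, $|Y-y_0|\le8k$ on $\Omega\cap B_{4k}(p_0)$.

The interval $I$ contains regular labels above $y_0+8k$ and below $y_0-8k$. Their slices separate $\Omega\cap B_{4k}(p_0)$ from the top and bottom of $\Omega$.

Suppose $B_{4k}(p_0)$ contained an uncovered disc of radius $\frac14$. The slices through its vertical diameter would have $w\ge\pi/16$. Their labels fill an interval of length at least $\frac14$, which is impossible for small $\eta_0$.

***Step 2. Comparison of slices.*** Choose $y_*\in I$ with $w(y_*)\le\eta/k$. Let $y\in I$ be regular. By (4.1),
$$\int_0^L|b\circ\gamma_y-b\circ\gamma_{y_*}|\le C\int_I\bar w\le C\eta.$$
We combine this with Lemma 3.2(ii) and the inequality $|\sqrt{1+b_1^2}-\sqrt{1+b_2^2}|\le(|b_1|+|b_2|)|b_1-b_2|$. This gives
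$$|\phi(x,y)-\phi(x,y_*)|\le C\big(w(y)+\eta/k\big)\qquad(0\le x\le L).\tag{4.2}$$
On a subinterval of $[0,L]$ of length at most $6k$, the function $\phi(\cdot,y_*)$ varies by at most $Ck\,w(y_*)^2\le C\eta/k$. Set $\alpha:=\frac12-\phi(x_0,y_*)$, where $x_0$ is the abscissa of $p_0$.

***Step 3. Conclusion.*** Let $S\in\mathcal S$ and $\bar w_S:=\bar w(Y(z_S))\le\eta$. The vertical unit segment centered at $z_S$ lies in $S$. Its labels fill an interval of length at least $\frac12$ within distance $1$ of $Y(z_S)$. So there is a regular $y\in I$ with $\gamma_y(x_S)\in S$ and $w(y)\le2\bar w_S$. Lemma 3.2(iii) and Step 2 yield
$$|\theta_S|+\|x_S-\alpha\|\le C(\bar w_S+\eta/k).$$

For fixed $y$, the centers of the squares $S\in\mathcal S$ with $|Y(z_S)-y|\le1$ lie within vertical distance $2$ of $\gamma_y$. There are at most $Ck$ of them. Hence $\sum_{\mathcal S}\bar w_S\le Ck\eta$. Since $\#\mathcal S\le Ck^2$, the lemma follows. ∎

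### 4.2 The cost of tilting pinned squares

For a constant $\eta\le\eta_0$, fixed in the next lemma, define
$$\mathcal B_k:=\Big\{y\in\Lambda:\int_{y-10k}^{y+10k}w>\eta\Big\},$$
and define $\tilde{\mathcal B}_k$ in the same way from $\tilde w$. These sets increase with $k$. The labels within distance $10k$ of $\{0,L\}$ have measure at most $Ck$. For the others we use Lemma 3.2(i) and Markov's inequality. Thus
$$|\mathcal B_k|+|\tilde{\mathcal B}_k|\le CkE\qquad(k\ge1).\tag{4.3}$$
For $t>0$ let $k(t):=\lceil t^{-1/2}\rceil$.

**Lemma 4.2.** *There are $\eta,t_1,c_1>0$ such that the following holds. Let $0<t\le t_1$ and $k=k(t)$. Let $p_0\in S_0\subset\Omega$, where $t/2<|\theta_{S_0}|\le t$, and assume $Y(p_0)\notin\mathcal B_k$ and $X(p_0)\notin\tilde{\mathcal B}_k$. Then*
$$\Gamma:=\sum\big\{g_S:\ z_S\in B_{3k}(p_0),\ t/4<|\theta_S|\le2t\big\}\ge c_1t.$$

*Proof.* Suppose $\Gamma<c_1t$. We take $t_1$ so small that $k\ge4$.

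***Step 1. The squares form a grid.*** Apply Lemma 4.1 in both directions. Then $B_{4k}(p_0)\subset\Omega$. After a translation of coordinates, each square with center in $B_{3k}(p_0)$ satisfies
$$z_S=q_S+d_S,\qquad q_S\in\mathbb Z^2,\qquad|d_S|+|\theta_S|\le C\eta,$$
where $q_{S_0}=0$ and $\sum_S|d_S|\le C\eta k$.

For small $\eta$, distinct squares have distinct $q_S$. Every $(i,j)$ with $0\le i,j\le k+1$ occurs, since otherwise $B_{1/4}((i,j))$ would be uncovered. We index these squares and their data by $(i,j)$.

By Lemma 3.1, the tilt of each neighbor of $S_{ij}$ differs from $\theta_{ij}$ by at most $Cg_{ij}$. If $c_1$ is small, induction along monotone lattice paths from $(0,0)$ gives
$$|\theta_{ij}-\theta_{00}|\le C\Gamma\le t/8.$$
At each step of the induction, all earlier squares on the path are counted in $\Gamma$. Hence all $\theta_{ij}$ have the same sign, $|\sin\theta_{ij}|\ge t/3$, and $\sum g_{ij}\le\Gamma$.

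***Step 2. Crossing slip lines waste area.*** Define the slips
$$s_{ij}:=\xi_{ij}\cdot(z_{i,j+1}-z_{ij}),\qquad r_{ij}:=\xi_{ij}^\perp\cdot(z_{i+1,j}-z_{ij}).$$
Fix $0\le i,j\le k$ and write $s=s_{ij}$, $r=r_{ij}$. Use coordinates in which $S_{ij}=[-\frac12,\frac12]^2$. The set $Q=[-\frac14,\frac54]^2$ meets only the squares $S_{ij}$, $S_{i+1,j}$, $S_{i,j+1}$ and $S_{i+1,j+1}$.

Rotate the last three about their centers until they are parallel to $S_{ij}$. By Lemma 3.1 the angles of rotation are $O(g_{ij})$. The four squares then overlap in area $O(g_{ij})$ and leave an area $O(g_{ij})$ of $Q$ uncovered.

If the centers of two horizontal neighbors have abscissae differing by $1+\lambda$, there is a gap or an overlap of area at least $|\lambda|/2$ in $Q$. The same applies to vertical neighbors. Up to errors $O(g_{ij})$, the four centers are therefore
$$(0,0),\quad(1,r),\quad(s,1),\quad(1+s,1+r).\tag{4.4}$$

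Move the squares to exactly these centers. The rectangle with opposite corners $(\frac12,\frac12)$ and $(\frac12+s,\frac12+r)$ is now covered twice if $sr>0$, and it is uncovered if $sr<0$. Together with (4.4), this proves
$$|s_{i+1,j}-s_{ij}|+|r_{i,j+1}-r_{ij}|+|s_{ij}r_{ij}|\le Cg_{ij}.\tag{4.5}$$
With all indices in $\{0,\dots,k\}$, put $s_j^*:=\min_i|s_{ij}|$ and $r_i^*:=\min_j|r_{ij}|$. Then (4.5) gives
$$\Big(\sum_js_j^*\Big)\Big(\sum_ir_i^*\Big)\le C\Gamma,\qquad\sum_j|s_{ij}|\le\sum_js_j^*+C\Gamma\quad\text{for each }i.\tag{4.6}$$

***Step 3. Both total slips are large.*** Return to the coordinates of Step 1. By (4.4),
$$x_{i,j+1}-x_{ij}=s_{ij}\cos\theta_{ij}-\sin\theta_{ij}+O(g_{ij}).$$
By averaging, there are $i\le k$, $j_1\le k/3$ and $j_2\in[2k/3,k]$ with $|d_{ij_1}|+|d_{ij_2}|\le C\eta/k$. Summing over $j_1\le j<j_2$ and using (4.6), we get
$$\frac{kt}9\le\frac{C\eta}k+\sum_js_j^*+C\Gamma.$$
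Since $kt\ge\sqrt t\ge1/k$, it follows that $\sum_js_j^*\ge\sqrt t/20$ for small $\eta$ and $c_1$. In the same way $\sum_ir_i^*\ge\sqrt t/20$. Now (4.6) gives $t/400\le Cc_1t$, which is false for small $c_1$. ∎

### 4.3 Proof of Theorem 2.1

Let $t$ range over the powers of $2$ in $(0,t_1]$. Let $P_t$ be the set of $p\in\Omega$ with
$$t/2<|\theta(p)|\le t,\qquad Y(p)\notin\mathcal B_{k(t)},\qquad X(p)\notin\tilde{\mathcal B}_{k(t)},$$
and let $P:=\bigcup_tP_t$. Integrating the conclusion of Lemma 4.2 over $p_0\in P_t$ gives
$$c_1t\,|P_t|\le Ck(t)^2\sum_{t/4<|\theta_S|\le2t}g_S.$$
Here $k(t)^2\le C/t$, and each square occurs for at most three values of $t$. By (2.2), $\int_P\theta^2\le CW$.

For regular $y$ set $\psi(y):=\int_0^L(\theta^21_P)\circ\gamma_y$. By Lemma 3.2(ii), the integral of $\psi$ over the regular labels is at most $CW$. We discard the labels with
$$w(y)>\tau,\qquad\text{or}\qquad\psi(y)>\tau,\qquad\text{or}\qquad y\in\mathcal B_{\lceil1/\tau\rceil}.$$
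By Lemma 3.2(i) and (4.3), they have measure at most $CE/\tau$ in $(0,L)$.

Let $y$ be a remaining label. Along its slice $|b|+|\theta|\le C\tau$. Hence (3.1) gives $b^2\le C\theta^2+C\tau(g+1_G)$ almost everywhere on the slice, and so
$$\phi(L,y)\le C\int_0^L\theta^2\circ\gamma_y+C\tau^2.$$
Points with $|\theta|\le\tau^2$ contribute at most $L\tau^4$ to the integral. Points of $P$ contribute at most $\tau$.

Any other point has $t/2<|\theta|\le t$ for some $t\in(\tau^2,C\tau]$, and $t\le t_1$ if $\tau_0$ is small. Since $k(t)\le\lceil1/\tau\rceil$, we have $y\notin\mathcal B_{k(t)}$. The point therefore has $X\in\tilde{\mathcal B}_{k(t)}$. By Lemma 3.2(iv) and (4.3), these points contribute at most
$$C\sum_{t\le C\tau}t^2\,k(t)E\le CE\tau^{3/2}.\qquad∎$$

## 5 Proof of the scaling law

### 5.1 Upper bound

The reduction to strips of tilted stacks goes back to [6]. The staircase between tilted rows and upright columns in Lemma 5.2 is the mechanism behind the $O(L^{3/5})$ constructions of [3, 10]. Parts (i) and (ii) of that lemma, and Step 2 below, reprove their bound in the form we need. Part (iii) and Step 3 give the sharp dependence on $\delta$.

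We use the right trapezoids
$$T(m,a,d):=\{(x,y):0\le y\le m,\ -d\le x\le ay\},$$
which have height $m$, slope $a$ and shorter base $d$.

**Proposition 5.1 (Upper bound).** *For large $L$ we have $W(L)\le C\min\{(1-\delta)L,\sigma\}$.*

*Proof.* The axis-parallel packing gives $W(L)\le2(1-\delta)L$. The bound $C\sigma$ relies on Lemma 5.2, whose proof does not use this proposition.

***Step 1. Strips.*** Let $m$ be large, and let $N=m+\delta'$ be an integer with $0<\delta'\le2$. Let $\nu$ be the least positive integer with $\sqrt{m^2+\nu^2}\ge N+\nu/m$, and put $a:=\nu/m$. Then $\nu\ge2$, and minimality gives
$$a\asymp m^{-1}+(\delta'/m)^{1/2},\qquad N+a\le m\sqrt{1+a^2}\le N+2a.$$
Hence a $1\times N$ stack tilted by $\arctan a$ fits into a parallelogram with height $m$, base $\sqrt{1+a^2}$ and slope $a$. It leaves an area at most $2a$.

Place such parallelograms side by side in a strip of width $m$ and length $\ell\ge2d_1+\nu$. They waste at most $2a\ell$. They can be arranged to leave two end pieces congruent to $T(m,a,d_1)$ and $T(m,a,d_2)$, where $d_1$ is prescribed and $d_1\le d_2\le d_1+2$.

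***Step 2. Rectangles with sides in $[R,2R]$ have waste $O(R^{3/5})$ for large $R$.*** Cut off two strips with widths in $[R^{4/5},R^{4/5}+1)$ so that the remaining rectangle has integer sides. Apply Step 1 to each strip with $\delta'\in[1,2)$ and $d_1=4/a$. Then $a\asymp R^{-2/5}$. By Lemma 5.2(ii), the waste is at most $C(Ra+m\sqrt a+1/a)\le CR^{3/5}$.

***Step 3. Dependence on $\delta$.*** Let $m_0:=L/\sigma+\delta L^2/\sigma^2$, and choose $m\in[m_0,m_0+1)$ with $m+\delta\in\mathbb N$. Then $cL^{2/5}\le m\le CL^{4/5}$. Cut $\Omega$ into a square with integer side and two strips of width $m$. Apply Step 1 with $\delta'=\delta$.

There is $d\le m$ with
$$W(T(m,a,d))\le C(m\sqrt a+m^{3/5}).$$
If $m>a^{-3/2}/10$, this is Lemma 5.2(ii) with $d=4/a$. Otherwise it is Lemma 5.2(iii) with $\tau=\max\{\sqrt a,m^{-2/5}\}$.

Take $d_1=d+m$. Each end piece then consists of a copy of $T(m,a,d)$ and a rectangle with sides in $[m,m+2]$. Using Step 2 for the rectangles,
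$$W(L)\le C\big(La+m\sqrt a+m^{3/5}\big)\le C\Big(\frac Lm+L\sqrt{\frac\delta m}+(\delta m^3)^{1/4}+m^{3/5}\Big).$$
The first two terms are at most $\sigma$ by the choice of $m$. The definition of $\sigma$ gives
$$L\le\sigma^{8/3},\qquad\delta L^2\le\sigma^{11/3},\qquad\delta^4L^6\le\sigma^{10},$$
and the first two of these imply $\delta L^3\le\sigma^7$. Hence $m\le C\sigma^{5/3}$ and $\delta m^3\le C\sigma^4$, which bounds the last two terms. ∎

**Lemma 5.2.** *The following statements hold for sufficiently small $a,\tau>0$.*

(i) *If $a\le\tau^2$, there is $d_0=d_0(a,\tau)\le4\tau^{-2}$ such that $W(T(m,a,d_0))\le C\tau^{-2}$ whenever $ma$ is a positive integer and $m\le\tau^{-3}/10$.*

(ii) *If $m>0$ and $d\ge4/a$, then $W(T(m,a,d))\le C(m\sqrt a+d)$.*

(iii) *Under the assumptions of* (i), *also $W(T(m,a,d_0))\le C(m\tau+\tau^{-3/2})$.*

*Proof.* Each time the width of the trapezoid grows by $1$, a new column of squares has to begin. We surround each of these defects by a triangular block of tilted rows.

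***Step 1. The building blocks.*** In the setting of (i), let $\nu:=ma$, $H:=100/\tau$ and $J:=\lfloor1/a-2H\rfloor$. Define angles by $\tau_1:=\tau$ and
$$\kappa_p:=1-\cos\tau_p,\qquad\tan\tau_{p+1}:=\tan\tau_p+(\sec\tau_p-1)\,\kappa_p/a.\tag{5.1}$$
As long as $\tan\tau_p\le2\tau$, the increment is at most $5\tau^4/a$. The sum of $\nu$ such increments is at most $\tau/2$. Thus $\tau\le\tau_p\le\tan\tau_p\le2\tau$ for $p\le\nu+1$.

For $1\le p\le\nu$ let $\beta_p\in[p/a-H,\,p/a-H+1)$, to be chosen in Step 3. Set
$$\ell_{p,j}(x):=\beta_p+(x-p)\tan\tau_p-j\sec\tau_p,\qquad N_{p,j}:=\lceil ja/\kappa_p\rceil.$$
*Block $p$* consists of $J$ rows. Row $j\in\{1,\dots,J\}$ is a stack of $N_{p,j}$ squares between the graphs of $\ell_{p,j}$ and $\ell_{p,j-1}$. Its leftmost corner has abscissa $p-N_{p,j}$. Put $D:=N_{1,J}\le3\tau^{-2}$, and note that $N_{p,J}$ is nonincreasing in $p$.

Since $D\tan\tau_p+J(\sec\tau_p-1)\le7/\tau$, block $p$ lies in the slab
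$$(p-1)/a+H/2\le y\le p/a-H/2.$$
At the right end of row $j$ we have
$$x\le p-N_{p,j}\kappa_p+\sin\tau_p\le p-ja+2\tau,\qquad y\ge p/a-j-2H.$$
Hence $x-ay\le300\tau$ there, and therefore on the whole row. So the blocks are disjoint and lie in
$$T:=\{0\le y\le m,\ -D\le x\le ay+300\tau\}.$$
This is a translate of $T(m,a,d_0)$ with $d_0:=D+300\tau$.

***Step 2. The space between the blocks.*** Consider the strips $V_q:=[q-1,q]\times\mathbb R$ for integers $-D<q\le\nu$. We say that block $p$ *occupies* $V_q$ if $i:=p-q$ satisfies $0\le i<N_{p,J}$. The blocks occupying a given strip are consecutive.

Only the rows with $j>j_i:=\lfloor i\kappa_p/a\rfloor$ can enter the interior of $V_q$. There they lie in the box
$$R_{p,q}:=[q-1,q]\times[\ell_{p,J}(q-1),\ell_{p,j_i}(q)].$$
Take the part of $V_q$ between heights $0$ and $m$ if $q\le0$, and between heights $\beta_q$ and $m$ if $q\ge1$. Remove the boxes. What remains are rectangles of width $1$, which we call *shafts*. They lie in $T$ and do not overlap the blocks.

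We claim that the area of $T$ outside the blocks and shafts is $O(m\tau)$. Block $p$ contains
$$M_p=\frac{aJ^2}{2\kappa_p}+O(J)$$
squares. Also $J=1/a+O(\tau/a)$ and $D\tau\le C\tau/a$. The boxes $R_{p,q}$ with $q<p$ therefore have total area
$$(M_p-J)\sec\tau_p+O(D\tau)=M_p+\frac{aJ^2}2-J+O(\tau/a)=M_p-\frac1{2a}+O(\tau/a).$$
The part of $T\cap V_p$ below height $\beta_p$ has area at most $\frac1{2a}+O(\tau/a)$. Finally, $T\cap\{x\ge\nu\}$ has area $O(\tau/a)$. These sets cover the complement of the shafts in $T$. Their total area is at most $\sum_pM_p+O(m\tau)$, which proves the claim.

***Step 3. Proof of (i).*** By (5.1), a shaft between blocks $p$ and $p+1$ has length
$$\ell_{p+1,J}(q-1)-\ell_{p,j_i}(q)=A_p+j_i-(\sec\tau_p-1)\big(i\kappa_p/a-j_i\big),$$
where
$$A_p:=\beta_{p+1}-\beta_p-2\tan\tau_{p+1}-J\sec\tau_{p+1}.$$
Choose the $\beta_p$ successively so that $A_p\equiv\sec\tau_p-1\pmod1$. Then each of these lengths exceeds an integer by at most $\sec\tau_p-1\le C\tau^2$. Filling these shafts with axis-parallel squares wastes at most $C\nu D\tau^2\le C\nu\le Cm\tau$.

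Every other shaft touches the top or the bottom of $T$. There are at most $2(D+\nu)$ of them, and each can be filled with waste less than $1$. Since $m\tau\le\tau^{-2}$, this proves (i).

***Step 4. Proof of (ii).*** A convex polygon can be packed with waste at most $C$ times its perimeter, by keeping the grid squares that it contains. This settles the case $m\le2/a$.

Otherwise let $\tau=\sqrt a$. Cut off slabs of height less than $1/a$ at the bottom and at the top. We can do this so that the remaining trapezoid has shorter base in $d_0+\mathbb N_0$ and height in $a^{-1}\mathbb N$. The two slabs cost $O(d+ma)$.

Along the slanted side, stack trapezoids from (i) of height $\lfloor a^{-1/2}/10\rfloor/a$, the last one possibly lower. There are at most $1+Cma^{3/2}$ of them, and each costs $O(1/a)$. The region to their left is a union of at most $d+ma$ rectangles of width $1$. Each of these costs less than $1$. Adding up gives (ii).

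***Step 5. Proof of (iii).*** We keep the construction of Step 3 but treat the shafts at the two ends more carefully.

The shafts below block $1$ are contained in $\{1-D\le x\le0,\ 0\le y\le\ell_{1,J}(x)\}$. This set overlaps no block and no other shaft. It is congruent to a trapezoid with height $D-1$, slope $\tan\tau$ and shorter base in $[H/2,2H]$. By (ii), it can be packed with waste $C(D\sqrt\tau+H)\le C\tau^{-3/2}$.

In the shaft above block $\nu$ in $V_{\nu-i}$, stack $j_i$ squares. By (5.1), the stack ends at a height in
$$\beta_\nu-i\tan\tau_{\nu+1}+[0,\sec\tau_\nu-1].$$
So all these stacks end below the line $y=\beta_\nu+(x-\nu+2)\tan\tau_{\nu+1}$, and within distance $O(\tau)$ of it. The area lost below the line is $O(D\tau)$. Above the line, these shafts form a trapezoid with height at most $D$, slope $\tan\tau_{\nu+1}$ and shorter base in $[H/2,2H]$. It costs $O(\tau^{-3/2})$, again by (ii).

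The number of remaining shafts is $\nu+D-N_{\nu,J}$. This is at most
$$\nu+1+\kappa_1^{-1}-\kappa_\nu^{-1}\le\nu+1+C\tau^{-3}(\tau_\nu-\tau_1)\le Cm\tau.$$
Each costs less than $1$, and (iii) follows. ∎

### 5.2 Lower bound

Throughout this section we write $\varepsilon:=E/L$.

**Proposition 5.3 (Lower bound).** *For large $L$ we have $W(L)\ge c\min\{(1-\delta)L,\sigma\}$.*

*Proof.* If $\delta\ge L^{-3/7}$, then $\sigma\le3\delta^{2/5}L^{3/5}\le3\delta L$. Lemma 5.4 gives $W\ge c(1-\delta)L$ or $E\ge c\sigma$.

If $\delta<L^{-3/7}$, then $\sigma\le3L^{3/7}$ and $\sigma\le2(\delta^{3/11}L^{6/11}+L^{3/8})$. So $E\ge c\sigma$, either because $E>L^{3/7}$ or by Lemma 5.5.

For large $L$, the bound $E\ge c\sigma$ implies $W\ge c\sigma/2$. ∎

#### 5.2.1 Lower bound for large $\delta$

**Lemma 5.4.** *We have $W\ge c(1-\delta)L$ or $E\ge c\min\{\delta L,\delta^{2/5}L^{3/5}\}$.*

*Proof.* Let $\tau=A\varepsilon$, with $A$ so large that the exceptional set in Theorem 2.1 has measure at most $L/4$. If $\tau>\tau_0$, then $E\ge cL$ and we are done. Otherwise, Theorem 2.1 and Lemma 3.2(i) provide a regular $y$ with
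$$w(y)\le CW/L,\qquad0\le\phi(L,y)\le C(\varepsilon+L\varepsilon^{5/2}).$$
By Lemma 3.2(iii), some integer lies within $CW/L$ of $L+\phi(L,y)$.

If this integer is at most $\lfloor L\rfloor$, then $1-\delta\le CW/L$. If not, it is at least $L+\delta$, and hence $\delta\le C(\varepsilon+L\varepsilon^{5/2})$. These are the two alternatives. ∎

#### 5.2.2 Lower bound for small $\delta$

For small $\delta$ we also use straight lines. Because $L$ is not an integer, a horizontal line with little waste must cross the top or bottom side of some square. By Theorem 2.1, at heights far from the integers this can happen only on few vertical slices.

**Lemma 5.5.** *Let $L$ be large, $\delta\le\frac14$ and $E\le L^{3/7}$. Then $E\ge c\,(\delta^{3/11}L^{6/11}+L^{3/8})$.*

*Proof.* A horizontal line *cuts* a square if it meets its top or bottom side. Define
$$f(y):=\min\Big\{1,\int_{y-10}^{y+10}w\Big\},\qquad f_S:=\inf_{p\in S}f(Y(p)).$$
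By Lemma 3.2(i), $\int_\Lambda f\le CE$.

***Step 1. Few squares are displaced.*** Let $\mathcal D$ be the set of squares $S\subset\Omega$ that are cut by a line at some height $y$ with $\|y\|\ge\frac14$.

Apply Theorem 2.1 to vertical slices with $\tau=c\min\{L^{-1/4},E^{-2/3}\}$, where $c$ is small. By Lemma 3.2(iii), every square $S\subset\Omega$ met by a nonexceptional vertical slice satisfies
$$|\theta_S|+\|y_S-\tfrac12\|\le\tfrac1{20}.$$
Such a square is not in $\mathcal D$. On the squares of $\mathcal D$, the label $X$ therefore takes values in a set of measure at most $CM$, where
$$M:=EL^{1/4}+E^{5/3}.$$
We apply Lemma 3.2(iv) with $f_1$ the indicator function of this set, once with $f_2=1$ and once with $f_2=f$. This gives
$$\sum_{S\in\mathcal D}(\varepsilon+f_S)\le CEM.\tag{5.2}$$

***Step 2. Estimate on a line.*** Let $\mathcal Y$ be the set of heights $y\in(0,L)$ such that $\|y\|\ge\frac14$, the line at height $y$ contains no vertex, and
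$$\int_{-2}^L(g+1_G)(x,y)\,dx\le C\varepsilon.$$
By (2.2), $|\mathcal Y|\ge L/4$ if this constant is large. We claim that for $y\in\mathcal Y$
$$\delta+\varepsilon\le C\sum_{S\subset\Omega\text{ cut at height }y}(\varepsilon+f_S).\tag{5.3}$$

Let $S_1,\dots,S_N\subset\Omega$ be the squares met by the line, from left to right. By (3.2), $|\theta_{S_i}|\le C\varepsilon$. Let $[x_i^-,x_i^+]\times\{y\}$ be the chord in $S_i$, and let $u_i^\pm:=u_{S_i}(x_i^\pm,y)$. The gaps on the line have total length $O(\varepsilon)$, and $L\varepsilon^2\le L^{-1/7}$. Hence, for large $L$,
$$U:=\sum_{i=1}^N(u_i^+-u_i^-)=\sum_{i=1}^N(x_i^+-x_i^-)\cos\theta_{S_i}\in\big[L-\tfrac14,L\big].$$
It follows that $\|U\|\ge\delta>0$. An uncut square contributes exactly $1$ to $U$, so at least one square is cut.

Now write
$$U=u_N^+-u_1^-+\sum_{i<N}(u_i^+-u_{i+1}^-).$$
Since $x_{S_1}\ge\frac12$ and $x_{S_N}\le L-\frac12$, (2.1) gives $0\le u_1^-\le C\varepsilon$ and $0\le1-u_N^+\le C\varepsilon$. If neither $S_i$ nor $S_{i+1}$ is cut, then $u_i^+-u_{i+1}^-=1$.

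Suppose that one of them, call it $S$, is cut. By (2.1),
$$\|u_i^+-u_{i+1}^-\|\le(x_{i+1}^--x_i^+)+\|x_{S_{i+1}}-x_{S_i}\|+C\varepsilon.$$
For each $p\in S$, both centers lie in $B_3(p)$. Lemma 4.1 with $k=1$ bounds the middle term by $Cf(Y(p))$; this bound is trivial if $f(Y(p))>\eta_0$. So the middle term is at most $Cf_S$. Summing over $i$,
$$\delta\le\|U\|\le C\varepsilon+C\sum_{S\text{ cut}}(\varepsilon+f_S).$$
The last sum is not empty, so it is at least $\varepsilon$. This proves (5.3).

***Step 3. Conclusion.*** Every square that occurs in (5.3) belongs to $\mathcal D$ and has tilt $O(\varepsilon)$. It is therefore cut at a set of heights of measure $O(\varepsilon)$. Integrating (5.3) over $\mathcal Y$ and using (5.2), we obtain $(\delta+\varepsilon)L\le C\varepsilon EM$. Equivalently,
$$\delta L^2+EL\le C\big(E^3L^{1/4}+E^{11/3}\big).\tag{5.4}$$
Keeping only the term $EL$ on the left gives $E\ge cL^{3/8}$. Then $L^{1/4}\le CE^{2/3}$, and (5.4) gives $\delta L^2\le CE^{11/3}$. This is the bound $E\ge c\,\delta^{3/11}L^{6/11}$. ∎
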